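\documentclass[11pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
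\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title[Rational points on degree one del Pezzo surfaces]{The order of magnitude in Manin's conjecture for a family of degree one del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $t^3+At+B\in\Z[t]$ be irreducible and let $Q(u,v)$ be a positive-definite integral quadratic form. We prove that the degree one del Pezzo surface
$$y^2=x^3+AxQ(u,v)^2+BQ(u,v)^3$$
has $\asymp T(\log T)^2$ rational points of height at most $T$, the order predicted by Manin's conjecture. Woo counted a thin subset of these points under a hypothesis on $(A,B,Q)$. We show, without that hypothesis, that the subset has order $T$.

The upper bound rests on an asymptotic formula with a power saving for the equation $\Tr(\delta\omega^2)=0$ in a cubic field, in the range where $\delta$ and $\omega$ have the same size. We derive it from expansion in $\SL_2(\F_\ell)$.
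\end{abstract}

\maketitle

\section{Introduction}

Reviewing the subject in December 2026, Colpo, Derenthal and Hwang \cite{CDH} observed that
\begin{quote}
Manin's conjecture for rational points remains open for ADE-cases of degree one.
\end{quote}
In this paper we prove the conjecture up to constant factors for the general member of a family of such surfaces.

Let $A,B\in\Z$ with $4A^3+27B^2\ne0$, and let $Q(u,v)$ be a positive-definite integral quadratic form. The surface
$$S_{A,B,Q}:\quad y^2=x^3+AxQ(u,v)^2+BQ(u,v)^3$$
in $\bP(2,3,1,1)$ is a del Pezzo surface of degree one with two conjugate $D_4$ singularities. Let $\tilde N(T)$ be the number of integer solutions with
$$yQ(u,v)\ne0,\qquad\gcd(x,u,v)=1,\qquad\max(|x|^{1/2},|y|^{1/3},|u|,|v|)\le T.$$
Each rational point with $yQ(u,v)\neq0$ and height at most $T$ is counted twice.

\begin{conjecture}[Batyrev--Manin \cite{BM}]\label{conj}
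We have $\tilde N(T)\sim C_{A,B,Q}T(\log T)^{\varrho-1}$, where $\varrho$ is the Picard rank over $\Q$ of the minimal desingularization of $S_{A,B,Q}$.
\end{conjecture}

Woo \cite[\S4]{Woo} computed $\varrho$. It equals $3$ in the general case, when $t^3+At+B$ is irreducible.

Upper bounds are known for some reducible cubics. Munshi \cite{Munshi} obtained $O(T^{5/4+\ve})$ when there is an imaginary quadratic factor, and Le Boudec \cite{LB1} obtained $O(T^{1+\ve})$ when there are three rational roots. The asymptotic formula of \cite{CDH} concerns a surface of degree one of a different kind, of Gorenstein index two.

The closest earlier work is that of Woo \cite{Woo}. Let $N(T)$ be the number of solutions counted by $\tilde N(T)$ that are \emph{integral with respect to the singularity}, meaning that $\gcd(x,Q(u,v))=1$. They form a thin set. Her main theorem gives, for an equivalent height,
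\begin{equation}\label{eq:woo}
N(T)=c_{A,B,Q}T+O\big(T(\log T)^{-10^{-8}}\big).
\end{equation}
It assumes that $(A,B,Q)$ is \emph{disassociated}: the splitting field $K_Q$ of $Q$ lies in the splitting field of no integral binary quartic with invariants $-4A$ and $-4B$. She checks that $c_{A,B,Q}>0$ only in examples. When it is positive, \eqref{eq:woo} gives $\tilde N(T)\gg T$.

We remove the integrality condition, and we allow every $Q$.

\begin{thm}\label{thm:main}
Let $t^3+At+B\in\Z[t]$ be irreducible and let $Q$ be any positive-definite integral binary quadratic form. Then, for large $T$,
$$T(\log T)^2\ll_{A,B,Q}\tilde N(T)\ll_{A,B,Q}T(\log T)^2.$$
\end{thm}

\begin{thm}\label{thm:integral}
Under the same assumptions, $N(T)\asymp_{A,B,Q}T$ for large $T$. In particular, the constant in \eqref{eq:woo} is positive for every disassociated triple with irreducible cubic.
\end{thm}

\begin{remark}
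The points counted in \eqref{eq:woo} thus make up a proportion $\asymp(\log T)^{-2}$ of all points. We do not obtain the asymptotic formula of Conjecture \ref{conj}, and we do not treat reducible cubics.
\end{remark}

Let $K=\Q(\theta)$, where $\theta^3+A\theta+B=0$. Let $\cO$ be its ring of integers and $\cO^\vee$ the dual lattice for the trace. Write $|\cdot|$ for the Euclidean norm given by the three complex embeddings. A descent leads from $S_{A,B,Q}$ to the equation
$$\Tr(\delta\omega^2)=0,\qquad\delta\in\cO^\vee,\quad\omega\in\cO,$$
whose solutions must be counted with a weight resembling the divisor function. If $|\delta|$ is much larger than $|\omega|$, one fixes $\omega$ and counts points in the lattice
$$\Lambda_\omega=\{\delta\in\cO^\vee:\Tr(\delta\omega^2)=0\}.$$
If $|\omega|$ is much larger than $|\delta|$, one fixes $\delta$ and counts points on a conic. Le Boudec \cite{LB1,LB2} used this dichotomy for the split algebra $\Q^3$, and Browning and Chan \cite{BC} used the lattices for general cubics.

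When $|\delta|\approx|\omega|$, each lattice and each conic contains about one point, so neither method controls the weight. For $\Q^3$ even an unweighted asymptotic formula was called ``far out of reach'' in \cite{LB2,BBS}. Our main analytic result covers this range. A star on a sum restricts it to primitive vectors.

\begin{thm}\label{thm:equi}
There is an $\eta>0$ with the following property. Let $1\le X\le U^{1+\eta}$ and $k\le U^\eta$, and let $\Psi:\cO^\vee\times\cO\to[-1,1]$ be periodic modulo $k$. Let $\E_\omega\Psi$ be the mean of $\Psi(\cdot,\omega)$ over the primitive classes of $\Lambda_\omega/k\Lambda_\omega$. Then
$$\sideset{}{^*}\sum_{X<|\omega|\le2X}\bigg(\ \sideset{}{^*}\sum_{\delta\in\Lambda_\omega,\ |\delta|\le U}\Psi(\delta,\omega)-\frac{6U^2}{\pi\det\Lambda_\omega}\E_\omega\Psi\bigg)\ll_KU^{2-\eta}X.$$
\end{thm}

To prove this we place $\omega$ on a line $\Tr(n\omega)=0$. As in Jutila's circle method \cite{Jutila}, we have enough freedom to require that the norm of $n$ has prime factors of prescribed sizes. On the line we meet two Hecke points related by a M\"obius transformation, a problem akin to the unipotent mixing conjecture of Blomer and Michel \cite{BMi}. Two small prime factors show that this transformation is not concentrated modulo a larger one, $\ell$. The flattening lemma of Bourgain and Gamburd \cite{BG} then applies. The pattern of the argument (a closing lemma, non-concentration, a spectral gap) is borrowed from \cite{BG} and from Lindenstrauss, Mohammadi and Wang \cite{LMW}.

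In \S\ref{sec:param} we reduce the upper bounds to Theorem \ref{thm:equi}, which is proved in \S\ref{sec:equi}. The lower bounds are proved in \S\ref{sec:lower}.

\section{Square factors of binary cubic forms}\label{sec:param}

\subsection{Notation}
\begin{itemize}
\item Implied constants may depend on $A,B,Q$ and $\ve$.
\item $f(t)=t^3+At+B$ and $F(a,b)=a^3+Aab^2+Bb^3=\Nm(a-b\theta)$. The number of roots of $f$ modulo $n$ is $\rho(n)$.
\item $q_\delta(\omega)=\Tr(\delta\omega^2)$. For $\delta\in\cO^\vee$, this form has an integral matrix on $\cO$, of determinant $\cN(\delta)=\disc(K)\Nm(\delta)$. We put $\omega^\#=\Nm(\omega)/\omega$.
\item $\chi$ is the quadratic character of $K_Q$, and $r=1*\chi$.
\item $M$ is a fixed, sufficiently divisible integer. In particular it is a multiple of $8Q(1,0)\disc(Q)\disc(f)$ and of all small primes.
\item $R$ is multiplicative, with $R(p^j)=j+1$ for $p\mid M$ and $R(p^j)=r(p^j)$ otherwise.
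\item $\psi(n)=\prod_{p\mid n}(1+C/p)$, where the constant $C$ may change from line to line.
\item For a lattice $\Lambda$ of rank two, $\bP(\Lambda/q)$ is the set of primitive classes modulo $q$, up to units.
\end{itemize}
The characters $\chi$ and $\chi\circ\Nm_{K/\Q}$ are nontrivial, so
\begin{equation}\label{eq:conv}
\sum_p\frac{\chi(p)}p\quad\text{and}\quad\sum_p\frac{\chi(p)\rho(p)}p\quad\text{converge.}
\end{equation}
If $\omega$ is primitive, the content of $\omega^2$ divides $\disc(K)$. Hence $\det\Lambda_\omega\asymp|\omega|^2$.

\subsection{The parameterization}
Take a solution counted by $\tilde N(T)$. Write $x=ga$ and $Q(u,v)=gb$, with $g,b>0$ and $\gcd(a,b)=1$. Then $y^2=g^3F(a,b)$. So $F(a,b)>0$ and $g=de^2$, where $d$ is the squarefree part of $F(a,b)$. Moreover,
$$Q(u,v)=bde^2,\qquad\gcd(u,v,de)=1,\qquad de^2\max(|a|,b)\ll T^2.$$
Given $a,b,e$, there are $O(R(bd)R(e))$ pairs $(u,v)$. To see this, count ideals of $K_Q$ prime by prime. A prime $p\nmid M$ that divides $de$ must split, and it leaves only two choices because $p\nmid\gcd(u,v)$.

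Let $\cP(H,D)$ be the set of coprime pairs with $b>0$, $F(a,b)>0$, $H\le\max(|a|,b)<2H$ and $D\le d<2D$.

\begin{prop}\label{prop:box}
For $H,D\ge1$ we have $\sum_{(a,b)\in\cP(H,D)}R(bd)\ll(HD)^{1/2}$.
\end{prop}

Since $\sum_{e\le Y}R(e)\ll Y$, each of the $O((\log T)^2)$ dyadic pairs $(H,D)$ then contributes $O(T)$ to $\tilde N(T)$. For $N(T)$ we have $d=e=1$, and summing $H^{1/2}$ over dyadic $H\ll T^2$ gives $O(T)$. So Proposition \ref{prop:box} implies both upper bounds.

For the rest of this section put $U=D^{1/3}$ and $X=(H/U)^{1/2}$, so that $(HD)^{1/2}=U^2X$.

\begin{lemma}\label{lem:descent}
For $(a,b)\in\cP(H,D)$ there are primitive $\delta\in\cO^\vee$ and $\omega\in\cO$ with
$$f'(\theta)\delta\omega^2=\lambda(a-b\theta),\qquad\cN(\delta)=\lambda'd,$$
where $\lambda,\lambda'$ lie in a fixed finite subset of $\Q^\times$. Every conjugate of $\delta$ has modulus $\asymp U$, we have $|\omega|\asymp X$, and $\omega^\#$ has bounded content.
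\end{lemma}

It follows that $q_\delta(\omega)=0$ and $q_{\theta\delta}(\omega)=-\lambda b$, and that $(\delta,\omega)$ determines $(a,b)$. We take $M$ divisible by the primes occurring in $\lambda,\lambda'$, and by the content of $\omega^\#$.

\subsection{Lattice points and a sieve majorant}\label{subsec:lemmas}
We freely use the fact that a convex symmetric region of area $V$ contains $O(1+V/\det\Lambda)$ primitive points of a plane lattice $\Lambda$.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a plane lattice, let $\gcd(q,k)=1$, and let $t\in\bP(\Lambda/q)$. Let $\lambda_1$ be the first minimum of $\Z t+q\Lambda$. Let $\mathcal R$ be a subset of the disc $|\bv|\le Z$ defined by $O(1)$ polynomial inequalities of bounded degree. If $\Psi:\Lambda/k\Lambda\to[-1,1]$ has mean $\E\Psi$ on the primitive classes, then
$$\sideset{}{^*}\sum_{\bv\in\mathcal R,\ \bv\in t}\Psi(\bv)=\frac{6\operatorname{area}(\mathcal R)\,\E\Psi}{\pi^2\det\Lambda\cdot\#\bP(\Lambda/q)}+O\Big(k^2\tau(q)\frac Z{\lambda_1}\log\Big(2+\frac Z{\lambda_1}\Big)\Big).$$
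\end{lemma}

\begin{lemma}\label{lem:crude}
There are $O(U_0^2X_0^{1+\ve})$ pairs of primitive vectors with $|\delta|\le U_0$, $|\omega|\le X_0$ and $q_\delta(\omega)=0$.
\end{lemma}

The next lemma is Shiu's argument \cite{Shiu} (compare \cite{CKPS}). We arrange it so that one majorant serves for many measures.

\begin{lemma}\label{lem:sieve}
Fix $C,C'\ge1$ and a lattice $L$. For each prime $p$ let $e_p\in\{0,1,\dots,\infty\}$ and $R_p\ge0$ be functions on $L\otimes\Z_p$. Assume that $R_p\le(e_p+1)^C$ where $e_p\ge1$, and that $|R_p-1|\le C/p$ where $e_p=0$. Assume also that $\mathbf 1_{e_p=j}$ and $R_p\mathbf 1_{e_p=j}$ are periodic modulo $p^{\lfloor C(j+1)\rfloor}$. Then for each $z\ge2$ there is a function $\nu\ge0$ on $L\otimes\hat\Z$ such that:
\begin{enumerate}
\item[(a)] $\nu$ is a sum of $z^{O_C(1)}$ functions, each with period and supremum $z^{O_C(1)}$;
\item[(b)] $\prod_{p\le z}R_p\prod_{p>z,\,e_p\ge1}R_p\ll_{C,C'}\nu$ wherever $\prod_pp^{e_p}\le z^{C'}$;
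\item[(c)] $\E\nu\ll_{C,C'}\prod_{4C<p\le z}\E R_p$ for every product probability measure that satisfies $\Pr(e_p\ge j)\le C\min(p^{-1},p^{-j/4})$ for all $p$ and $j\ge1$.
\end{enumerate}
\end{lemma}

The condition in (c) holds if $e_p=v_p(G)$ for a binary quartic form $G$ of bounded content. Here one may use Haar measure on all vectors or on the primitive vectors.

\subsection{Reducing Proposition \ref{prop:box} to Theorem \ref{thm:equi}}
We may assume that $H$ is large and that $X\gg1$.

\subsubsection{The range $X\le U^{1+\eta/2}$}
Put $G(\delta,\omega)=q_{\theta\delta}(\omega)\cN(\delta)$, so that $R(bd)\ll R(|G|)$. For fixed $\omega$, this is a binary quartic form on $\Lambda_\omega$. Over $\mathbb C$ it is the restriction of $\delta_1\delta_2\delta_3\sum\theta_i\delta_i\omega_i^2$ to the plane $\sum\delta_i\omega_i^2=0$. It vanishes identically only if two of the $\omega_i$ vanish, that is, if $\omega^\#=0$. By the Nullstellensatz, its content divides a constant times a fixed power of the content of $\omega^\#$.

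Apply Lemma \ref{lem:sieve} on $\cO^\vee\times\cO$, with $z$ a small power of $U$. Take $e_p=0$ if $p^{v_p(M)+1}\mid\omega^\#$ and $e_p=v_p(G)$ otherwise, and take $R_p=R(p^{e_p})$. By the previous paragraph, (c) applies uniformly in $\omega$ to Haar measure on the primitive vectors of $\Lambda_\omega\otimes\hat\Z$.

For $p\nmid M\Nm(\omega)$, multiplication by $f'(\theta)\omega^2$ identifies $\Lambda_\omega\otimes\Z_p$ with $\Z_p+\Z_p\theta$. It turns $G$ into a unit times $bF(a,b)$. Therefore
\begin{equation}\label{eq:mean}
\E R_p=1+\frac{\chi(p)(1+\rho(p))}p+O(p^{-2}).
\end{equation}
At the other primes the mean is $1+O(1/p)$. So $\E_\omega\nu\ll\psi(\Nm\omega)$ by \eqref{eq:conv}. Applying Theorem \ref{thm:equi} to each periodic component of $\nu$, we get
$$\sum_{\cP(H,D)}R(bd)\ll\frac{U^2}{X^2}\sum_{0<|\omega|\ll X}\psi(\Nm\omega)+z^{O(1)}U^{2-\eta}X\ll U^2X.$$
In the last step, expand $\psi$ as a divisor sum. A squarefree $m\le X$ divides $\Nm\omega$ for $O(X^3\tau(m)^2/m)$ values of $\omega$, and larger $m$ are negligible.

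\subsubsection{The range $X>U^{1+\eta/2}$}
Now $Y=(X/U)^{1/2}$ exceeds a fixed power of $H$. Fix a $\delta$ arising in Lemma \ref{lem:descent}. Write $|\cN(\delta)|=d_0d_1$, where $d_1$ is the part of $d$ coprime to $M$. Then $d_0\ll1$.

We cover the zeros of $q_\delta$ by lattices, as in \cite{HB}. Put $s_p(\delta)=2$ if $q_\delta$ is a product of two non-proportional linear forms modulo $p$, and $s_p(\delta)=0$ otherwise. For $p\mid d_1$ the form has rank two modulo $p$. No primitive zero lies in its radical, since $p^2\nmid\cN(\delta)$. So the primitive zeros lie in $\prod_{p\mid d_1}s_p(\delta)$ sublattices $\Lambda\subset\cO$ of index $d_1$. On each of them, $q_\delta/d_1$ is integral of determinant $\pm d_0$. We keep only those $\Lambda$ that contain an $\omega$ from Lemma \ref{lem:descent}.

In a suitable basis of $\Lambda$ beginning with a primitive zero,
$$q_\delta/d_1=2c_1x_1x_3+c_2x_2^2+2c_3x_2x_3+c_4x_3^2,\qquad|c_1^2c_2|=d_0.$$
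Multiplied by $c_2$, this is $(c_2x_2+c_3x_3)^2-x_3((c_3^2-c_2c_4)x_3-2c_1c_2x_1)$. Invert this substitution and multiply by $2d_0^2$. We obtain a linear map $\phi:\Z^3\to\cO$ with $q_\delta\circ\phi=cd_1(x_2^2-x_1x_3)$. Both $c$ and $\det(\phi)/d_1$ divide a fixed power of $M$. Put
$$\Phi(\bv)=\phi(v_1^2,v_1v_2,v_2^2),\qquad G(\bv)=q_{\theta\delta}(\Phi(\bv)).$$
Every primitive zero $\omega\in\Lambda$ equals $\Phi(\bv)/j$ for some primitive $\bv$ and some $j\mid2d_0^2$. Hence $R(b)\ll R(|G(\bv)|)$.

The forms $q_\delta/U$ lie in a compact set of nondegenerate real forms. So $\phi/U$ is the symmetric square of some $\gamma\in\SL_2(\R)$, followed by a bounded map with bounded inverse. Thus $|\Phi(\bv)|\asymp U|\gamma\bv|^2$, and our vectors satisfy $|\gamma\bv|\ll Y$.

The content of $G$ is bounded, as we check in three cases.
\begin{itemize}
\item If $p\mid d_1$, then $p\nmid b$, so $G$ takes a value prime to $p$.
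\item If $p\nmid Md_1$, the roots of $G$ modulo $p$ correspond to the points of $\bP^2$ at which $f'(\theta)\delta\omega^2$ is a scalar. There are exactly four such points over $\overline\F_p$. Let $\rho_\delta(p)$ be the number of rational ones.
\item If $p\mid M$ and $p^j\mid G$, then $q_{\theta\delta}\circ\phi$ is a multiple of $x_2^2-x_1x_3$ modulo $p^j$. This gives $\theta\in\Q+p^{j-O(1)}(\cO\otimes\Z_p)$, so $j=O(1)$.
\end{itemize}
Let $z$ be a small power of $Y$. Lemmas \ref{lem:lattice} and \ref{lem:sieve} give
\begin{equation}\label{eq:conic}
\sideset{}{^*}\sum_{|\gamma\bv|\ll Y,\ G(\bv)\ne0}R(|G(\bv)|)\ll Y^2\psi(d_1)\Pi_\delta(z)+\frac{Y^{3/2}}{\lambda_1},\qquad\Pi_\delta(z)=\prod_{\substack{p\le z\\p\nmid Md_1}}\Big(1+\frac{\chi(p)\rho_\delta(p)}p\Big),
\end{equation}
where $\lambda_1\ll1$ is the first minimum of $\gamma\Z^2$. The form $q_\delta$ has a zero of size $O(U\lambda_1^2)$. By Lemma \ref{lem:crude}, the sum of $1/\lambda_1$ over all $(\delta,\Lambda)$ is $O(U^{3+\ve})$. So the last term in \eqref{eq:conic} is acceptable even after multiplication by $R(d)$, since $U^3Y^2=U^2X$.

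Let $z'=2U^{c'}\le z$, with $c'>0$ small. We claim that $\Pi_\delta(z)\ll\Pi_\delta(z')$. The four points above, taken over $\overline\Q$, define a quartic algebra that is unramified outside $Md_1$. Their three pairings correspond to the embeddings of $K$, so the Galois group contains a $3$-cycle. Hence no factor of the algebra contains $K_Q$. On each factor, $\chi\circ\Nm$ is therefore a nontrivial Hecke character, with analytic conductor $(2U)^{O(1)}$. The Hadamard product of its $L$-function gives the one-sided bound $-L'/L(\sigma)\le O(\log2U)$ for $1<\sigma\le3$. Integrating from $1+1/\log z$ to $1+1/\log z'$ proves the claim.

It remains to show that
$$\sum_\delta R(d_1)\psi(d_1)\Pi_\delta(z')\prod_{p\mid d_1}s_p(\delta)\ll U^3.$$
Apply Lemma \ref{lem:sieve} on $\cO^\vee$, at level $z'$, with $(e_p,R_p)=(0,1)$ for $p\mid M$. For $p\nmid M$ take
$$(e_p,R_p)=\begin{cases}\big(1,\ (1+\chi(p))\psi(p)s_p(\delta)\big),&p\mid\cN(\delta),\\\big(0,\ 1+\chi(p)\rho_\delta(p)/p\big),&p\nmid\cN(\delta).\end{cases}$$
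Counting pairs $(\delta,\omega)$ shows that $\rho_\delta(p)$ has mean $1$ on $(\cO/p)^\times$. Suppose instead that $\delta$ vanishes at just one prime above $p$, of degree one. Then $s_p(\delta)$ is governed by the quadratic character of the norm of $\delta$ in the complementary quadratic algebra, so it also has mean $1$. The remaining classes have density $O(p^{-2})$. Hence \eqref{eq:mean} holds again, and summing $\nu$ over $|\delta|\ll U$ gives the bound. \qed

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:descent}]
Write $(a-b\theta)=\mathfrak d\mathfrak w^2$ with $\mathfrak d$ squarefree. Above each $p\nmid\disc(f)$, at most one prime divides $a-b\theta$, and it has degree one. So $\Nm(\mathfrak d)/d$ lies in a finite set. Choose $\mathfrak c$ from a fixed set of integral class representatives so that $\mathfrak{wc}=(\omega)$. Put $\delta=(a-b\theta)/(f'(\theta)\omega^2)$.

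Both $a-b\theta$ and $(a-b\theta)^\#=a^2+Ab^2+ab\theta+b^2\theta^2$ have bounded content. Since $\omega$ divides $\Nm(\mathfrak c)(a-b\theta)$, so do $\omega$ and $\omega^\#$. Also $(f'(\theta)\delta)=\mathfrak{dc}^{-2}$. Hence rational scalars from a finite set make $\delta$ and $\omega$ primitive. Finally, replace $(\delta,\omega)$ by $(\epsilon^2\delta,\epsilon^{-1}\omega)$, where the unit $\epsilon$ balances the conjugates of $\delta$. Then $U|\omega|^2\asymp H$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
Apply M\"obius inversion to the divisors $g$ of $\bv$. Write $g=g_1g_2$ with $g_1=\gcd(g,q)$. Then $\bv/g$ runs over the nonzero points of $\Z t+(q/g_1)\Lambda$, whose minimum is at least $\lambda_1/g_1$. If $g_2\le Z/\lambda_1$, Davenport's lemma \cite{Dav} replaces the count by its expected value, with error $O(k^2Z/(g_2\lambda_1))$. Otherwise there are no points, and the expected value is $O(Z^2/(g_2\lambda_1)^2)$. The expected values sum to the stated main term.
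\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
If $X_0\le U_0$, sum $O(1+U_0^2/|\omega|^2)$ over $\omega$. Otherwise we use \cite[Theorem 6]{BHB}. It states that a ternary form of determinant $\pm m\ne0$, whose $2\times2$ minors have greatest common divisor $s$, has $O(\tau(m)(1+X_0s^{1/2}m^{-1/3}))$ primitive zeros of size at most $X_0$. The matrix of $q_\delta$ is primitive, so $s^2\mid m$. Each $m\ll U_0^3$ arises from $O(U_0^\ve)$ values of $\delta$. Now sum over $m$ and $s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sieve}]
We first arrange that $R_p=1$ wherever $e_p=0$. For $p\le4C$ or $p>z$, simply redefine $R_p$. For each other prime, toss an independent coin with success probability $C/p$. Where $(e_p,R_p)=(0,1+\epsilon/p)$, replace this pair by $(1,1+\epsilon/C)$ on success and by $(0,1)$ on failure. The old product in (b) is the average of the new one over the coins.

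When outcomes are weighted by the new product, the success probabilities are at most $3C/p$. By Markov's inequality, at least half of the average comes from outcomes in which the successful primes have product at most $z^{6C}$. So a majorant for the new data, with $C'+6C$ in place of $C'$, averages to a majorant for the old data.

Now let $c=\prod p^{e_p}\le z^{C'}$. The product in (b) is $O(z^{1/10})$. If $p^{e_p}>z^8$ for some $p\le z$, we majorize it by $z^{1/10}\sum_{p\le z}\mathbf 1_{p^{e_p}>z^8}$, which has mean $O(z^{-9/10})$. This is acceptable, because the product in (c) is $\gg(\log z)^{-O(1)}$.

Otherwise list the prime powers $p^{e_p}$ with $p\le z$ in increasing order of $p$. Let $k$ be the longest initial product with $k\le z^{16}$. If the list is exhausted, put $s=0$. If not, then $k>z^8$, and the next prime lies in $(z^{1/(s+1)},z^{1/s}]$ for some $s\ge1$. In both cases, $c/k$ has no prime factor up to $z^{1/(s+1)}$. So $c/k$ contributes $\ll\min(C_1^s,z^{1/10})$ to the product, for some $C_1=C_1(C,C')$.

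Let $\sigma_{k,s}\ge0$ be an upper bound beta sieve of dimension $2C$ and level $z^{O_C(1)}$ \cite[Ch.~6]{FI}. It sifts $c$ by the primes $p\nmid k$ in $(4C,z^{1/(s+1)}]$. We complete the definition of $\nu$ by adding
$$\sum_{0\le s\ll\log z}\min(C_1^s,z^{1/10})\sum_k\sigma_{k,s}\prod_{p\mid k}R_p\mathbf 1_{e_p=v_p(k)}.$$
Here $k\le z^{16}$ is $z$-smooth. For $s\ge1$ it is also $z^{1/s}$-smooth and exceeds $z^8$. Then (a) and (b) hold.

For (c), use the fundamental lemma of the sieve. When $s\ge1$, also insert the factor $(k/z^8)^\alpha\geq1$, where $\alpha=\min(C_2s/\log z,1/10)$. For $p\le z^{1/s}$ we have $\E R_p(p^{\alpha e_p}-1)\ll\alpha(\log p)/p$, and these terms have bounded sum. So the sum over $k$ has mean
$$\ll(s+1)^{2C}z^{-8\alpha}\prod_{4C<p\le z}\E R_p.$$
If $C_2$ is large, summing over $s$ gives (c).
\end{proof}

\section{Equidistribution of the lattices $\Lambda_\omega$}\label{sec:equi}

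\subsection{Notation}
Let $E(\omega)$ be the expression in parentheses in Theorem \ref{thm:equi}. Choose a small $\eta_1>0$, then a much smaller $\eta_2$, and then a much smaller $\eta$. Put
$$L_1=X^{\eta_1},\quad L_2=L_1^{1/100},\quad L_3=L_2^{1/100},\quad P=X^{\eta_2},\quad Z=PX^{1/2}.$$
Lemma \ref{lem:crude} gives $\sum^*_\omega\lambda_1(\Lambda_\omega)^{-1}\ll X^{2+\ve}$. So Lemma \ref{lem:lattice} gives $\sum^*_\omega|E(\omega)|\ll k^2U^{1+\ve}X^2$, which suffices if $U>XP^{1/100}$. From now on we may assume that $X$ is large, that $U\le XP^{1/100}$, and that $k\le P$. Then $E(\omega)\ll P^{1/50}$, and it is enough to prove
\begin{equation}\label{eq:goal}
\sideset{}{^*}\sum_{X<|\omega|\le2X}E(\omega)\ll X^3P^{-1/6}.
\end{equation}

\subsection{Decomposition into lines}
For $n\in\cO^\vee$ let $c_i(n)$ be the number of primes in $(L_i,2L_i]$ that divide $\cN(n)$, scaled to have mean $1$ on $\cO^\vee$. Put $c=c_1c_2c_3$. By the prime ideal theorem, $c(n)\ll X^\ve$ for $0<|n|\le Z$, and $c^2$ has mean $O(X^\ve)$. Define
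$$W(\omega)=\sideset{}{^*}\sum_{n\in\omega^\perp,\ |n|\le Z}c(n),\qquad\omega^\perp=\{n\in\cO^\vee:\Tr(n\omega)=0\}.$$

\begin{lemma}\label{lem:lines}
For a constant $c_K>0$ we have $\sum^*_{X<|\omega|\le2X}\big|W(\omega)-c_KZ^2/|\omega|\big|\ll X^{3+\ve}P^{9/5}$.
\end{lemma}
\begin{proof}
The determinant of $\omega^\perp$ is a constant multiple of $|\omega|$. Put $Y=P^{1/10}$. The number of $\omega$ for which $\omega^\perp$ has a primitive vector $e$ shorter than $X^{1/2}/Y$ is $\ll\sum_eX^2/|e|\ll X^3Y^{-2}$. Each of these $\omega$ contributes $O(X^\ve P^2)$.

For the other $\omega$, take a reduced basis $e,e'$ of $\omega^\perp$. It has size $O(YX^{1/2})$ and determines $\pm\omega$. We have $n=se+te'$ with coprime $s,t\ll PY$. By Lemma \ref{lem:lattice} there are $c_KZ^2/|\omega|+O(X^\ve PY)$ such $n$. So it remains to estimate
$$\sum_{|e|,|e'|\ll YX^{1/2}}\Big(\sideset{}{^*}\sum_{s,t\ll PY}\mathbf 1_{|se+te'|\le Z}\,(c(se+te')-1)\Big)^2,$$
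where by positivity $e,e'$ now run freely over $\cO^\vee$.

Expand the square, and count $(e,e')$ in residue classes inside a convex region. The total error is $O(L_1^{O(1)}X^{5/2})$. If $(s,t)\ne\pm(s',t')$, then $0<|st'-s't|<L_3$. So $se+te'$ and $s'e+t'e'$ are independent modulo all the primes involved, and the main term vanishes. The other terms give $O(X^{3+\ve}P^2Y^8)$. By Cauchy's inequality, these $\omega$ contribute $O(X^{3+\ve}P^{7/5})$.
\end{proof}

For primitive $n$ put $\Gamma=\Gamma_n=\{\omega\in\cO:\Tr(n\omega)=0\}$, so that $\det\Gamma\asymp|n|$. Put $I=2|\cN(n)|$. By Lemma \ref{lem:lines} and partial summation, \eqref{eq:goal} follows if, for every $X'\in[X,2X]$,
\begin{equation}\label{eq:goal2}
\sideset{}{^*}\sum_{|n|\le Z}\ \sum_{\ell_1,\ell_2,\ell_3}\bigg|\sideset{}{^*}\sum_{\omega\in\Gamma_n,\ X'<|\omega|\le2X}E(\omega)\bigg|\ll X^3P^{3/2}.
\end{equation}
Here $\ell_i\in(L_i,2L_i]$ runs over the primes dividing $I$. There are $O(1)$ triples for each $n$.

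We discard those $n$ for which $I<X^{3/2}=(Z/P)^3$, or for which some $\ell_i^2$ divides $I$. There are $O(Z^3/P)$ of them. For the first kind, fix two coordinates of $n$. For the second, the density is $O(\ell_i^{-2})$ for each prime. Each $n$ has $O(X^2/|n|)$ vectors $\omega$, so the discarded terms contribute
$$\ll P^{1/50}X^2(Z^3/P)^{2/3}\ll X^3P^{3/2}.$$
For the remaining $n$ we have
\begin{equation}\label{eq:size}
X^2\ll|n|I\ll P^4X^2.
\end{equation}

\subsection{The M\"obius transformation attached to a line}\label{subsec:mobius}
Fix $n$ and $\ell=\ell_1,\ell_2,\ell_3$. Orient $\Gamma$, and let $[\cdot,\cdot]$ be its determinant pairing. Let $\cS\cong\Z^3$ be the group of integer-valued quadratic forms on $\Gamma$. Write $\omega\circ\omega'\in\cS$ for the form $\xi\mapsto[\omega,\xi][\omega',\xi]$, and put
$$\cL=\{q_\delta|_\Gamma:\delta\in\cO^\vee\}\subset\cS.$$
If $\omega_1,\omega_2$ is a basis of $\Gamma$, a Vandermonde determinant shows that $\omega_1^2,\omega_1\omega_2,\omega_2^2$ span a sublattice of index $|\cN(n)|$ in $\cO$. Hence $[\cS:\cL]=I$.

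In Euclidean norms, the map $\delta\mapsto q_\delta|_\Gamma$ is bounded and has determinant $\asymp I/|n|^3$. The form $\omega\circ\omega'$ has norm $\asymp|\omega||\omega'|/|n|^2$. Therefore
\begin{equation}\label{eq:norm}
q_\delta|_\Gamma=\omega\circ\omega'\quad\Longrightarrow\quad\frac{|\omega||\omega'|}{|n|^2}\ll|\delta|\ll\frac{|\omega||\omega'||n|}I.
\end{equation}

Let $\omega\in\Gamma$ be primitive. Evaluation at $\omega$ maps $\cS$ onto $\Z$, with kernel $\omega\circ\Gamma$. It maps $\cL$ onto the multiples of the content of $\omega^2$. So $\cL+\omega\circ\Gamma$ has bounded index in $\cS$, and
\begin{equation}\label{eq:ident}
\Lambda_\omega\cong\{\omega'\in\Gamma:\omega\circ\omega'\in\cL\}.
\end{equation}

Put $m=I/\ell$, and let $m'$ be one of $m$, $m/\ell_2$, $m/\ell_3$. For a class $t\in\bP(\Gamma/m')$, represented by a primitive $\omega$, define
$$\Gamma_t=\Z\omega+m'\Gamma,\qquad\Gamma_t^*=\{\omega'\in\Gamma:\omega\circ\omega'\in\cL+m'\cS\}.$$
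Both lattices depend only on $t$, contain $m'\Gamma$, and have index $\asymp m'$. Call $t$ \emph{balanced} if both have first minimum at least $V=(|n|m')^{1/2}/P$.

\begin{lemma}\label{lem:balanced}
All but $O(X^\ve m'P^{-2})$ classes are balanced.
\end{lemma}
\begin{proof}
A shortest vector has the form $j\omega'$, with $j\mid m'$ and $\omega'$ primitive. Let $t'$ be the class of $\omega'$. By symmetry, $j\omega'\in\Gamma_t^*$ if and only if $j\omega\in\Gamma_{t'}^*$, and the same holds without stars. This confines $\omega$ to a lattice of index $\gg m'/j$, and hence $t$ to $O(jX^\ve)$ classes. So the number of unbalanced classes is
$$\ll X^\ve\sum_{j\mid m',\ j\le V}j\Big(1+\frac{V^2}{j^2|n|}\Big)\ll X^{2\ve}(V+m'P^{-2}).$$
Finally, $V\ll PX\ll m'P^{-2}$.
\end{proof}

For balanced $t$ choose oriented reduced bases $\alpha_t:\Z^2\to\Gamma_t$ and $\alpha_t^*:\Z^2\to\Gamma_t^*$. Then
\begin{equation}\label{eq:basis}
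P^{-1}(|n|m')^{1/2}|\bx|\ll|\alpha_t\bx|,\ |\alpha_t^*\bx|\ll P(|n|m')^{1/2}|\bx|.
\end{equation}
The image of $\omega\circ\omega'$ in $\cS/(\cL+\ell\cS)\cong\F_\ell$ is a bilinear form on $\Gamma/\ell\Gamma$. It is nondegenerate, by the bounded index noted above. So orthogonality defines an element $\sigma\in\PGL(\Gamma/\ell\Gamma)$. We put
$$g_t=(\alpha_t^*)^{-1}\sigma\alpha_t\in\PGL_2(\F_\ell).$$

Call an element of $\PGL_2(\F_\ell)$ \emph{small} if it is represented by an integer matrix with entries at most $\ell^{1/10}$ in absolute value. Call $t\in\bP(\Gamma/m)$ \emph{good} if $t$ and its reductions modulo $m/\ell_2$ and $m/\ell_3$ are balanced, and $g_t$ is not small.

\begin{lemma}\label{lem:good}
The vectors $\omega$ whose class is not good contribute $O(X^3P)$ to \eqref{eq:goal2}.
\end{lemma}
\begin{proof}
By \eqref{eq:size}, a class modulo $m$ contains $\ll X^2/(|n|m)\ll\ell$ of our vectors. By Lemma \ref{lem:balanced}, the balancing conditions remove $\ll\sum_nX^{2+\ve}/(|n|P^2)\ll X^{3+\ve}$ terms.

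Suppose that $t$ is balanced and that $g_t$ is represented by a small matrix $\gamma$. Each prime dividing $m$ divides $\alpha_t(1,j)$ for at most one residue class of $j$. By Legendre's sieve, there is an $\bx=(1,j)$ with $j\ll X^\ve$ such that $\omega=\alpha_t\bx$ is primitive. The form $\omega\circ\alpha_t^*\gamma\bx$ lies in both $\cL+m\cS$ and $\cL+\ell\cS$, hence in $\cL$. It gives a nonzero $\delta\in\Lambda_\omega$. By \eqref{eq:size}, \eqref{eq:norm} and \eqref{eq:basis},
$$P^{-1}XL_1^{-1/2}\ll|\omega|\ll P^4XL_1^{-1/2},\qquad|\delta|\ll P^5XL_1^{-9/10}.$$
By Lemma \ref{lem:crude} there are $\ll P^{O(1)}X^3L_1^{-23/10}$ such $\omega$. Each lies in $\Gamma_n$ for $\ll P^3L_1^{1/2}$ values of $n$, and $(\omega,n,\ell)$ determines $t$. So the classes with $g_t$ small contain $\ll P^{O(1)}X^3L_1^{-4/5}$ terms in all.
\end{proof}

\subsection{Non-concentration and expansion}
For $g\in\PGL_2(\F_\ell)$, let $\nu(g)$ be the proportion of classes $t\in\bP(\Gamma/m)$ that are good and have $g_t=g$.

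\begin{lemma}\label{lem:noncon}
For all $\xi_0,\xi_1\in\bP^1(\F_{\ell^2})$ we have $\nu\{g:g\xi_0=\xi_1\}\ll L_3^{-1/5}$.
\end{lemma}
\begin{proof}
Let $i\in\{2,3\}$. Group the classes $t$ into \emph{$i$-fibres} according to their reduction $s$ modulo $m/\ell_i$. Each fibre has $\ell_i+1$ elements. For good $t$ we can write
$$\alpha_t=\alpha_s\beta_t,\qquad\alpha_t^*=\alpha_s^*\beta_t^*,\qquad g_t=(\beta_t^*)^{-1}g_s\beta_t.$$
Here $\beta_t,\beta_t^*$ are integer matrices of determinant $\ell_i$, with entries $O(P^2\ell_i^{1/2})$. Within a fibre the $\beta_t$ are distinct.

Pila \cite{Pila} proved that an absolutely irreducible affine surface of degree two has $O(V^{3/2+\ve})$ integer points of size at most $V$, uniformly in the surface. The section of $\{\det=\ell_i\}$ by a linear hyperplane is such a surface, since $\det$ has rank at least two on the hyperplane. We deduce:
\begin{itemize}
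\item[$(\ast)$] Any set of more than $\ell_i^{4/5}$ good classes in an $i$-fibre contains four whose matrices $\beta_t$ are linearly independent over $\Q$.
\end{itemize}
These four matrices remain independent modulo $\ell$, because their $4\times4$ determinant is smaller than $\ell$.

\emph{Step 1: $\nu(g)\le\ell_2^{-1/5}$ for every $g$.} If not, then by $(\ast)$ some $2$-fibre contains four good classes with $g_t=g$ and with independent matrices $\beta_1,\dots,\beta_4$. Put $M_j=\operatorname{adj}(\beta_1)\beta_j$ and $M_j^*=\operatorname{adj}(\beta_1^*)\beta_j^*$. Let $\gamma$ be a matrix representing $g$. Then $\gamma M_j$ and $M_j^*\gamma$ are proportional and have the same determinant, so
$$\gamma M_j\equiv\pm M_j^*\gamma\pmod\ell\qquad(1\le j\le4).$$
The $M_j$ span $M_2(\F_\ell)$. So any other solution $\gamma'$ of this linear system, with the same signs, has $\gamma^{-1}\gamma'$ scalar. The system therefore has rank three. By Cramer's rule, $\gamma$ is proportional to an integer matrix with entries $O((P^4\ell_2)^3)$. Thus $g$ is small, a contradiction.

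\emph{Step 2.} Call a $3$-fibre \emph{rich} if it contains more than $2\ell_3^{4/5}$ good classes with $g_t\xi_0=\xi_1$. This condition reads $g_s\beta_t\xi_0=\beta_t^*\xi_1$. The fibres that are not rich contribute at most $2\ell_3^{-1/5}$.

Prescribing the point $\beta_t\xi_0$ is a nontrivial linear condition on $\beta_t$. So in a rich fibre, $(\ast)$ shows that $\beta_t\xi_0$ takes at least three values on these classes. Then $g_s$ is determined by $\xi_0,\xi_1$ and six of the matrices $\beta_t,\beta_t^*$. For each good $t$ in the fibre, $g_t$ is determined by two more. So all rich fibres together give at most $\ell_3^{17}$ values of $g_t$. By Step 1 they contribute $\ll L_3^{17}L_2^{-1/5}=L_3^{-3}$.
\end{proof}

\begin{lemma}\label{lem:expand}
There is an absolute constant $\kappa>0$ such that, for all $h_1,h_2:\bP^1(\F_\ell)\to\R$,
$$\sum_g\nu(g)\Big|\sum_\xi h_1(\xi)h_2(g\xi)-\frac1{\ell+1}\sum_\xi h_1(\xi)\sum_\xi h_2(\xi)\Big|\ll\ell^{-\kappa}\|h_1\|_2\|h_2\|_2.$$
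\end{lemma}
\begin{proof}
We use \cite[Proposition 2]{BG}, which is the following statement. Fix $0<\gamma<3/4$. Let $\pi$ be a symmetric probability measure on $\SL_2(\F_\ell)$ with $\|\pi\|_\infty<\ell^{-\gamma}$ and $\|\pi\|_2>\ell^{-3/2+\gamma}$. Suppose that $\pi*\pi$ gives mass less than $\ell^{-\gamma}$ to every proper subgroup. Then, for large $\ell$, we have $\|\pi*\pi\|_2<\ell^{-\gamma'}\|\pi\|_2$ with $\gamma'=\gamma'(\gamma)>0$.

Split $\nu$ into four parts, according to the square class of $\det g$ and the sign of the expression inside the absolute value. Parts of mass at most $L_3^{-1/10}$ are negligible. Normalize any other part, translate it into $\mathrm{PSL}_2(\F_\ell)$, and lift it to a probability measure $\nu'$ on $\SL_2(\F_\ell)$.

By Dickson's classification, a proper subgroup of $\SL_2(\F_\ell)$ has a subgroup of index at most $120$ that fixes a point of $\bP^1(\F_{\ell^2})$. So, by Lemma \ref{lem:noncon}, $\nu'$ gives mass $O(L_3^{-1/10})$ to every coset of a proper subgroup. Let $\pi$ be the convolution of $\nu'$ with its reflection. All convolution powers of $\pi$ inherit this bound.

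Iterating the quoted result gives $\|\pi^{*j}\|_2\le\ell^{-5/4}$ for some $j=O(1)$. Nontrivial irreducible representations have dimension at least $(\ell-1)/2$. By Plancherel's formula, $\pi^{*j}$ acts on them with norm $O(\ell^{-1/4})$. Hence $\nu'$ has norm $O(\ell^{-1/(8j)})$ on the functions of mean zero on $\bP^1(\F_\ell)$.
\end{proof}

Since $\kappa$ is absolute, we may choose $\eta_2$ after it.

\subsection{Proof of Theorem \ref{thm:equi}}
Let $t$ be good. For $\bx,\by\in\Z^2$, let $\delta(\bx,\by)\in\ell^{-1}\cO^\vee$ be the element corresponding to the form $\alpha_t\bx\circ\alpha_t^*\by$. It is bilinear in $\bx$ and $\by$. Since $\ell$ is invertible modulo $k$, we can define
$$\Theta_t(\bx,\by)=\Psi(\delta(\bx,\by),\alpha_t\bx)\,\mathbf 1_{X'<|\alpha_t\bx|\le2X}\,\mathbf 1_{|\delta(\bx,\by)|\le U}.$$
By \eqref{eq:size}, \eqref{eq:norm} and \eqref{eq:basis}, this is supported in $\cB\times\cB$, where $\cB=[-P^5\ell^{1/2},P^5\ell^{1/2}]^2$. Each point of $\bP^1(\F_\ell)$ has $O(P^{10})$ primitive representatives in $\cB$.

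Suppose that $\omega=\alpha_t\bx$ is primitive. By \eqref{eq:ident}, $\Lambda_\omega$ is the image under $\delta(\bx,\cdot)$ of the index $\ell$ lattice of vectors $\by$ that are proportional to $g_t\bx$ modulo $\ell$. Inside $\cB$, a vector of this lattice is primitive in it exactly when it is primitive in $\Z^2$. Also, by Lemma \ref{lem:lattice},
$$\sideset{}{^*}\sum_{\by\in\Z^2}\Theta_t(\bx,\by)=\frac{6\ell U^2}{\pi\det\Lambda_\omega}\E_\omega\Psi+O(P^{O(1)}\ell^{1/2}).$$
Consequently
$$E(\omega)=\sideset{}{^*}\sum_\by\Theta_t(\bx,\by)\Big(\mathbf 1_{\by=g_t\bx}-\frac1{\ell+1}\Big)+O(P^{O(1)}\ell^{-1/2}),$$
where the equality $\by=g_t\bx$ is taken in $\bP^1(\F_\ell)$.

We sum this over primitive $\bx$, and detect the primitivity of $\alpha_t\bx$ by $\sum_{j\mid m,\,j\mid\alpha_t\bx}\mu(j)$. Put $J=P^{30}$. For squarefree $j\mid m$, the condition $j\mid\alpha_t\bx$ defines a lattice of index $j$. So the terms with $j>J$ contribute $O(X^\ve P^{20}\ell/J)$.

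For each $j\le J$, cut $\cB$ into $J^2$ equal squares, and cut each square into residue classes modulo $jk$. The resulting cells do not depend on $t$. For two cells $\mathcal X,\mathcal Y$ put
$$D_t(\mathcal X,\mathcal Y)=\sideset{}{^*}\sum_{\bx\in\mathcal X}\ \sideset{}{^*}\sum_{\by\in\mathcal Y}\Big(\mathbf 1_{\by=g_t\bx}-\frac1{\ell+1}\Big).$$
The inequalities defining $\Theta_t$ have bounded degree. So $\Theta_t$ is constant on $\mathcal X\times\mathcal Y$, except within $O(J^3)$ of the $J^4$ pairs of squares. An exceptional pair of cells contributes at most $|D_t(\mathcal X,\mathcal Y)|+2\#\mathcal X\#\mathcal Y/\ell$. The sum of $E(\omega)$ over the class $t$ is therefore
$$\ll X^\ve P^{20}\ell/J+P^{O(1)}\ell^{1/2}+\sum_{j\le J}\sum_{\mathcal X,\mathcal Y}|D_t(\mathcal X,\mathcal Y)|.$$
The last sum has $P^{O(1)}$ terms. We average each term over good $t$ by Lemma \ref{lem:expand}. There $h_1$ and $h_2$ count primitive representatives in $\mathcal X$ and $\mathcal Y$, so $\|h_i\|_2\ll P^{10}\ell^{1/2}$.

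There are $O(X^\ve I/\ell)$ classes. So for each $n$ the good classes contribute
$$\ll X^\ve I\big(P^{-10}+P^{O(1)}\ell^{-1/2}+P^{O(1)}\ell^{-\kappa}\big)\ll Z^3P^{-9}.$$
Summing over $n$ gives $O(X^3P^{-3})$. Together with Lemma \ref{lem:good}, this proves \eqref{eq:goal2}. \qed

\section{Lower bounds and an example}\label{sec:lower}

We combine Daniel's level of distribution argument \cite{Daniel} with Iwaniec's use of the half-dimensional sieve \cite{Iw}. For a single Ch\^atelet surface, a lower bound of this kind was proved by Iwaniec and Munshi \cite{IM}. We need uniformity in a square divisor of $F$.

\subsection{A correlation sum}
Put $q_0=Q(1,0)$ and $b_0=q_0M^4$. Fix $C_0$ so large that $F(a,b_0m)$ is positive and $\asymp H^3$ on the box
$$C_0H<a\le2C_0H,\qquad H/2<m\le H.$$
Let $\gamma>0$ be a small constant. Let $w\le H^{\gamma/10}$ be squarefree and coprime to $M$, with $\sum_{p\mid w}1/p\le1$. Let $\xi$ be a root of $f$ modulo $w^2$. Let $\cA=\cA(H,w,\xi)$ be the set of coprime pairs $(a,m)$ in the box with
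$$a\equiv m\equiv1\pmod M,\qquad a\equiv\xi b_0m\pmod{w^2}.$$
In this section we write $d=F(a,b_0m)/w^2$. Then $\gcd(m,dw)=1$ and $\chi(m)=\chi(d)=1$.

\begin{prop}\label{prop:lower}
If $\gamma$ is small enough and $H$ is large, then $\sum_\cA r(md)/\psi(md)\gg_\gamma H^2/w^2$.
\end{prop}
\begin{proof}
Implied constants in this proof do not depend on $\gamma$, provided that $H$ is large in terms of $\gamma$.

\emph{Upper bounds.} For $k\le H^{2/3}$ coprime to $Mw$, we claim that
\begin{equation}\label{eq:upper}
\sum_\cA r(md)\psi(md)\ll\frac{H^2}{w^2},\qquad\sum_{\cA:\ m/k\text{ prime}}r(d)\ll\frac{\psi(k)H^2}{kw^2\log H}.
\end{equation}
Write $m=km'$ and $a=\xi b_0km'+w^2j$, with $k=1$ for the first sum. Then $d$ is a cubic form in $(j,m')$. It is primitive, since the coefficient of $j^3$ is $w^4$ and the coefficient of $jm'^2$ is prime to $w$. Both variables run over intervals of length $\gg H^{1/3}$.

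Apply Lemma \ref{lem:sieve} with $e_p=v_p(m'd)$ for $p\nmid M$, and with $z$ a small power of $H$. For the first sum the local means are given by \eqref{eq:mean} when $p\nmid Mw$. For the second, take $R_p=0$ if $p\mid m'$ and $p\le z$, and $R_p=r(p^{v_p(d)})$ otherwise. The mean is then $1+(\chi(p)\rho(p)-1)/p+O(p^{-2})$ when $p\nmid Mkw$. Now \eqref{eq:conv} gives \eqref{eq:upper}.

\emph{Level of distribution.} Let $k\le H^{1/2-\gamma}$ be squarefree and coprime to $Mw$. Since $\chi(d)=1$, we have $r(d)=2\sum_{l\mid d,\,l\le\sqrt d}\chi(l)$, where a term $l=\sqrt d$ has half weight. Only $l$ coprime to $Mk$ can occur when $k\mid m$.

The conditions $k\mid m$, $l\mid d$ and $a\equiv\xi b_0m\pmod{w^2}$ define $\prod_{p\mid l,\,p\nmid w}\rho(p)$ classes in $\bP^1(\Z/klw^2\Z)$. Apply Lemma \ref{lem:lattice} to each class. Each lattice has first minimum $\lambda_1\ll H^{1-\gamma/2}w^{1/2}$. A vector with $m\ne0$ lies in $O(H^\ve)$ of the lattices, because $k\mid m$ and $l\mid F(a,b_0m)\ne0$. A nonzero vector with $m=0$ has length at least $l$. So, summed over $k$ and $l$, the errors are $O(H^{2-\gamma/2+\ve}w^{1/2})$.

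The main term is a positive constant times
$$\frac1{\#\bP^1(\Z/kw^2\Z)}\iint\sum_{l\le\sqrt d}\frac{\chi(l)h(l)}l\,da\,dm.$$
Here $h$ is multiplicative. The value $h(p^j)$ is $0$ for $p\mid Mk$, is $1$ for $p\mid w$, and is $\rho(p)p/(p+1)$ otherwise. The Dirichlet series of $\chi h$ equals $L(s,\chi\circ\Nm_{K/\Q})$ times a series whose absolute sum at $s=2/3$ is $O(H^\ve)$. Partial sums of $\chi\circ\Nm_{K/\Q}$ up to $Y$ are $O(Y^{2/3})$. So we may complete the sum over $l$, with error $O(H^{\ve-1/3})$. By \eqref{eq:conv}, we obtain
\begin{equation}\label{eq:level}
\sum_{k\le H^{1/2-\gamma}}\Big|\sum_{\cA:\ k\mid m}r(d)-g(k)V\Big|\ll VH^{-\gamma/5},
\end{equation}
with $k$ restricted as above. Here $V\asymp H^2/w^2$, and $g$ is multiplicative with $g(p)=1/p+O(p^{-2})$.

\emph{The sieve.} Let $k\le H^\gamma$ be squarefree, coprime to $Mw$, and composed of primes that split in $K_Q$. Sift the multiples $m$ of $k$, weighted by $r(d)$, by the inert primes $p\nmid Mw$ below $z=H^{1/2-3\gamma}$. Use the level $z^s=H^{1/2-2\gamma}$.

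In dimension $1/2$, the lower bound sieve gives the expected main term times $\mathsf f(s)+o(1)$, up to the remainder sum. Here $\mathsf f(s)\gg\sqrt{s-1}$ for $1\le s\le2$ \cite[Theorem 11.13 and Ch.~14]{FI}. We sum over $k$, using \eqref{eq:level} and $\sum_kg(k)\gg(\gamma\log H)^{1/2}$. The total weight that survives is
$$\gg V\cdot\gamma^{1/2}(\log H)^{-1/2}\cdot(\gamma\log H)^{1/2}=\gamma V.$$

A surviving $m$ satisfies $m<z^3$ and $\chi(m)=1$. So either all its prime factors split, or $m=m_0p_1p_2$ with inert primes $z\le p_1\le p_2$ and with $m_0\le H^{6\gamma}$ composed of split primes. In the first case there are at most $r(m)$ choices of $k$, and in the second at most $r(m_0)$. By \eqref{eq:upper}, the second case has total weight
$$\ll\frac V{\log H}\sum_{m_0\le H^{6\gamma}}\frac{r(m_0)\psi(m_0)}{m_0}\sum_{z\le p_1\le H^{1/2}}\frac1{p_1}\ll\gamma^2V.$$
For small $\gamma$ we conclude that $\sum_\cA r(md)\gg\gamma V$. Cauchy's inequality and the first bound in \eqref{eq:upper} complete the proof.
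\end{proof}

\subsection{The lower bound in Theorem \ref{thm:main}}
Write $Q=q_0u^2+q_1uv+q_2v^2$. For an integer $\zeta$ of $K_Q$, the equation
\begin{equation}\label{eq:rep}
2q_0u+\big(q_1+\sqrt{\disc Q}\big)v=2q_0M\zeta
\end{equation}
defines integers $u,v$ with $Q(u,v)=q_0M^2\Nm\zeta$.

Let $H\le T^{1/4}$ and $(a,m)\in\cA$. Write $F(a,b_0m)=d_*w_*^2$ with $d_*$ squarefree. Then $md_*$ is the square of a unit modulo $M$. By genus theory, the class of each of the $r(md_*)$ ideals $\fa$ of norm $md_*$ is a square.

Consider the ideals $\ft$ that are coprime to $Mmd_*\bar\ft$, have norm $e\le cTw_*/H^2$, and make $\fa\ft^2=(\zeta)$ principal. By M\"obius inversion there are $\gg Tw_*/(H^2\psi(md_*))$ of them. Applying \eqref{eq:rep} to $M\zeta$ gives the point
$$(ad_*e^2,\ d_*^2w_*e^3,\ u,\ v)\in S_{A,B,Q}(\Q).$$
It has height at most $T$ if $c>0$ is small, and passing to a primitive representative only lowers the height. The point determines $a/m$ and the fractional ideal $(\zeta/e)=\fa\ft/\bar\ft$. So these points are distinct.

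Since $r(md_*j^2)\le r(md_*)\tau(j^2)$, we have
$$\sum_{w\mid w_*}w\,r\big(mF(a,b_0m)/w^2\big)\ll w_*\psi(w_*)\,r(md_*).$$
Let $H$ run over the powers of two in $[T^{1/5},T^{1/4}]$. Then Proposition \ref{prop:lower} gives
$$\tilde N(T)\gg\sum_H\frac T{H^2}\sum_{w,\xi}w\sum_{\cA(H,w,\xi)}\frac{r(md)}{\psi(md)}\gg T\sum_H\sum_w\frac{\rho(w)}w.$$
By Markov's inequality, the restriction $\sum_{p\mid w}1/p\le1$ removes at most a proportion $\sum_{p\nmid M}3p^{-2}<1/2$ of the last sum. That sum is therefore $\gg\log H$, and so $\tilde N(T)\gg T(\log T)^2$. \qed

\subsection{The lower bound in Theorem \ref{thm:integral}}
Take $w=1$ and $H=cT^{1/2}$ with $c>0$ small. For $(a,m)\in\cA$ and $b=b_0m$, put
$$x=(3a^2+Ab^2)^2-8aF(a,b),\qquad n=4bF(a,b).$$
The duplication formula for $y^2=f(t)$ shows that $F(x,n)$ is a square $y^2$. It is nonzero because $f$ is irreducible. We have $x\equiv a^4\pmod b$, and $b$ is even. A common prime factor of $x$ and $F(a,b)$ would divide $\disc(f)$, whereas $F(a,b)\equiv1\pmod M$. So $\gcd(x,n)=1$. Also, $x/n$ determines $a/b$ up to four possibilities.

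We may assume that every ideal class of $K_Q$ has a fixed representative $\ft$ with $\Nm\ft\mid M$. For each ideal $\fa$ of norm $md$, choose such a $\ft$ with $\fa\ft^2=(\zeta)$, and apply \eqref{eq:rep} to $2M\zeta/\Nm\ft$. This gives $\gg r(md)$ solutions of $Q(u,v)=n$. The resulting points have height $O(H^2)$. By Proposition \ref{prop:lower}, $N(T)\gg H^2\gg T$. \qed

\subsection{The surface $S_{0,2,u^2+uv+v^2}$}
Consider
$$y^2=x^3+2(u^2+uv+v^2)^3.$$
The binary quartic $4b(a^3+2b^3)$ has invariants $0$ and $-8$, and its splitting field contains $K_Q=\Q(\sqrt{-3})$. So this triple is not disassociated, and \eqref{eq:woo} does not apply to it. Since $t^3+2$ is irreducible, our theorems give $N(T)\asymp T$ and $\tilde N(T)\asymp T(\log T)^2$.

\end{document}
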